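\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{Invariant random compacts and the Subspace Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

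\begin{abstract}
Consider the action on the circle of a semigroup of natural numbers containing five multiplicatively independent elements. We show that every invariant random compact which is almost surely infinite carries an invariant random nonatomic measure. It follows that the action is IC-rigid whenever Lebesgue measure is its only nonatomic invariant measure. This classifies the invariant random compacts of all semigroups of polynomial growth, and reduces the classification for five or more independent generators to Furstenberg's conjecture. The main tool is a new quantitative Subspace Theorem whose bound is almost linear in the dimension, where the bound of Evertse and Ferretti is exponential.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Summary of the main results}

Let $\Sigma\subset\N$ be a multiplicative semigroup, acting on $\T=\R/\Z$ by the maps $T_n(x)=nx$. The action extends to the space $\CK(\T)$ of nonempty compact sets. Following Kra and Schmieding~\cite{KS}, an invariant Borel probability measure on $\CK(\T)$ is an \emph{invariant random compact} (IRC). It is \emph{nonfinitary} if almost every set is infinite, and the action is \emph{IC-rigid} if $\delta_\T$ is the only such measure.

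When $\Sigma$ is generated by two multiplicatively independent numbers, Furstenberg~\cite{Fur} showed that $\T$ is the only infinite compact invariant set, and Kra and Schmieding ask whether the action is IC-rigid. Schmieding~\cite{Sch} answers this for IRCs satisfying a dimension assumption. Without such an assumption, IC-rigidity is known for much larger semigroups, such as the semigroup of all $r$th powers~\cite{KS2,FS}. Other abelian examples appear in~\cite{KKL}.

IC-rigidity could fail in two ways. The random set might carry, in an invariant way, a nonatomic measure other than Lebesgue measure, which would contradict Furstenberg's conjecture on invariant measures. Or it might carry no such measure at all, as happens for the countable IRCs constructed in~\cite{KS} for other systems. We exclude the second possibility, with no hypothesis on entropy or dimension.

\begin{theorem}\label{th:main}
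If $\Sigma$ contains five multiplicatively independent elements, then the following hold.
\begin{enumerate}
\item\label{it:carry} For every nonfinitary IRC $\mu$, there is a random pair $(K,\nu)$ with $\Sigma$-invariant law such that $K$ has law $\mu$ and $\nu$ is a nonatomic probability measure on $K$.
\item\label{it:card} The law of the cardinality $|K|\in\N\cup\{\infty\}$ is a weak* continuous function of the IRC.
\item\label{it:arc} For every open arc $I$ there is $c(I)>0$ such that, under every nonfinitary IRC, $K$ meets $I$ with probability at least $c(I)$.
\end{enumerate}
\end{theorem}

In particular, under any IRC almost every set is finite or uncountable. Thus for these actions the weak IC-rigidity of~\cite{KS} is equivalent to IC-rigidity, in contrast with the Chacon system. Theorem~\ref{th:main} also turns rigidity of measures on $\T$ into rigidity of measures on $\CK(\T)$.

\begin{theorem}\label{th:rigid}
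Suppose $\Sigma$ contains five multiplicatively independent elements and Lebesgue measure is the only nonatomic $\Sigma$-invariant probability measure on $\T$. Then the action is IC-rigid. Every ergodic IRC other than $\delta_\T$ is the image, under $(x_1,\dots,x_k)\mapsto\{x_1,\dots,x_k\}$, of a measure on some $\T^k$ which is invariant under a subtorus and supported on finitely many of its rational cosets.
\end{theorem}

A theorem of Einsiedler and Fish~\cite{EiF} verifies the hypothesis in the following case.

\begin{corollary}\label{cor:growth}
If $\liminf_{N\to\infty}\log|\Sigma\cap[1,N]|/\log N>0$, then the conclusions of Theorem~\ref{th:rigid} hold.
\end{corollary}

For a finitely generated semigroup such as $\langle2,3,5,7,11\rangle$, Theorem~\ref{th:main} is unconditional, but IC-rigidity is obtained only as a consequence of Furstenberg's conjecture. We do not settle the case of two generators.

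To prove Theorem~\ref{th:main}, we bound the proportion of time that two orbits spend very close together. Frequent close approaches at a given scale solve an inequality of the kind controlled by the Subspace Theorem, in a number of variables that grows as the frequency decreases. Summing over scales therefore requires bounds that are polynomial in the dimension. The quantitative theory of Schmidt~\cite{Schm}, Evertse and Schlickewei~\cite{ES}, and Evertse and Ferretti~\cite{EvF} does not provide these: the numbers of intervals and of subspaces in~\cite{EvF} contain the factor $2^{2n}$. Our second main result removes this exponential dependence.

Let $F$ be a number field and $S$ a set of $s\ge1$ places. For $v\in S$, let $\ell_{v1},\dots,\ell_{vn}$ be linearly independent linear forms in $n$ variables over $F$, with real \emph{weights} $c_{v1},\dots,c_{vn}$. For $v\notin S$, take the coordinate forms with weights zero. We call these data a \emph{system}. Its \emph{twisted height} with parameter $t>0$ is
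\begin{equation}\label{eq:twisted}
h_t(x)=\sum_v\max_i\bigl(\log|\ell_{vi}(x)|_v+tc_{vi}\bigr),
\end{equation}
which extends to nonzero $x\in\Qbar^n$ (see Section~\ref{sec:systems}).

\begin{theorem}\label{th:subspace}
There is an absolute constant $C$ with the following property. Every system in $n\ge2$ variables with
\[
\sum_{v}\sum_i c_{vi}=0\quad\text{and}\quad\sum_v\bigl(\max_ic_{vi}-\min_ic_{vi}\bigr)\le1
\]
has a proper subspace $T\subset\Qbar^n$ for which the statements below hold. Let $\CH\ge1$ bound the logarithmic heights of the system and of $T$, let $0<\eps\le1$, and set
\[
m=\lceil128\eps^{-2}\log4s\rceil,\qquad\omega=(2ns/\eps)^{Cn}.
\]
\begin{enumerate}
\item The $t\ge\omega^m\CH$ for which $h_t(x)\le-\eps t$ has a solution $x\notin T$ lie in fewer than $m$ intervals of the form $[a,\omega a]$.
\item The solutions of $h_t(x)\le-\eps t$, for all $t\ge(2ns/\eps)^C\CH$ together, lie in
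\[
O\bigl(n\,\eps^{-3}\log(2s)\log(2ns/\eps)\bigr)
\]
proper subspaces, with an absolute implied constant.
\end{enumerate}
\end{theorem}

Passing to the normalization of the weights in~\cite{EvF} changes $\eps$ by a factor of at most $n$. The intervals in~\cite{EvF} are shorter than ours, and the bounds there involve the number of distinct forms in place of $s$.

Our proof follows the method of Faltings and W\"ustholz~\cite{FW}, with a descent modeled on Faltings' product theorem~\cite{Fa,Ev1}. The main change is that the auxiliary polynomial is constructed on an infinitesimal thickening of a product variety. All derivatives are then taken in the ambient space, and the losses caused by the degrees of the varieties do not compound. That the method of~\cite{FW} allows the weights to vary from point to point was noted by Evertse~\cite{Ev2}; see also~\cite{St}. Counting exceptional scales to control digits is an idea we take from Bugeaud and Evertse~\cite{BE}, and the Subspace Theorem was applied to periodic orbits in~\cite{CRZ}.

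\subsection{Questions}
With $r$ generators, our argument requires the convergence of $\sum k^{4-r}\log k$ over powers of two. This is the source of the number five.

\begin{question}
Does Theorem~\ref{th:main} hold for two multiplicatively independent generators?
\end{question}

By Theorem~\ref{th:main}, the next question is equivalent to IC-rigidity of the action.

\begin{question}
For $\Sigma=\langle2,3,5,7,11\rangle$, does every invariant random nonatomic probability measure on $\T$ have full support almost surely?
\end{question}

\subsection{Outline of the paper}
Section~\ref{sec:background} states the results we quote. We prove Theorem~\ref{th:subspace} in Section~\ref{sec:subspace}, and apply its main step to orbits near zero in Section~\ref{sec:holes}. The results on IRCs are proved in Section~\ref{sec:ircs}.

\section{Background}\label{sec:background}

\subsection{Systems and semistability}\label{sec:systems}
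The absolute values $|\cdot|_v$ of $F$ are normalized so that $h(x)=\sum_v\log\max_i|x_i|_v$ is the absolute logarithmic Weil height. Over a finite extension $F'$, each term of a sum over places, such as~\eqref{eq:twisted}, is replaced by its average over the extensions $|\cdot|_w$ of $|\cdot|_v$, with weights $[F'_w:F_v]/[F':F]$. The height $h(P)$ of a polynomial is that of its coefficient vector, and the height of a subspace is that of its Pl\"ucker vector. The height of a system is that of the vector consisting of $1$ and all coefficients of its forms.

For each $v\in S$, a system filters the space $V$ of linear forms over $\Qbar$ by the spans of $\{\ell_{vi}:c_{vi}\ge a\}$, for $a\in\R$. Subspaces, quotients, and tensor products inherit filtrations. The \emph{slope} $\slope(E)$ of a nonzero space with such filtrations is the sum, over $v\in S$, of the average weight of a basis adapted to the filtration at $v$. Among the subspaces of maximal slope there is one containing all the others, the \emph{destabilizing subspace}. For a system it is defined over $F$, by uniqueness. If it is the whole space, the space (or the system) is \emph{semistable}. Nonzero quotients of a semistable space $E$ have slope at least $\slope(E)$.

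\begin{theorem}[Faltings and W\"ustholz~{\cite[Section 4]{FW}}]\label{th:FW}
In characteristic zero, tensor products of semistable spaces are semistable.
\end{theorem}

\subsection{Heights of varieties}
Varieties are taken over $\Qbar$. On a product of projective spaces, let $H_j$ be the hyperplane class of the $j$th factor, and let $\bar H_j$ be this class with the metrics given by the maximum norm at every place. Below, $Y$ is an effective cycle of dimension $k$, and the $\bar M_i$ are nonnegative integer combinations of the $\bar H_j$. For an irreducible $Y$ in a single projective space, set $\hat h(Y)=\bar H^{k+1}\cdot Y/\deg Y$. This vanishes when $Y$ is the whole space. We use the following properties of arithmetic intersection numbers~\cite{BGS,Zh}.
\begin{enumerate}
\item[(H1)] $\bar M_0\cdots\bar M_k\cdot Y$ is symmetric, multilinear, and nonnegative.
\item[(H2)] Let $P$ have multidegree $(d_j)$ and at most $N$ monomials, and set $\CL=\sum d_jH_j$. If $P$ vanishes on no component of $Y$, then
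\[
\bar M_1\cdots\bar M_k\cdot(Y\cdot\divi P)\le\bar M_1\cdots\bar M_k\bar\CL\cdot Y+(h(P)+\log N)\,M_1\cdots M_k\cdot Y.
\]
\item[(H3)] (Projection formula.) If $Y$ is irreducible and its $j$th projection $Y_j$ has dimension $a$, then
\[
\bar H_j^{a+1}\bar M_1\cdots\bar M_{k-a}\cdot Y=\hat h(Y_j)\,H_j^aM_1\cdots M_{k-a}\cdot Y.
\]
\item[(H4)] (Zhang's inequality.) On an irreducible subvariety $Y$ of a projective space, the points of height at most $\hat h(Y)+1$ are Zariski dense.
\end{enumerate}

We also need Siegel's lemma. The following form combines the theorem of Bombieri and Vaaler~\cite{BV} with Hadamard's inequality for the height of a subspace.

\begin{lemma}\label{lem:siegel}
Let a subspace of $\Qbar^N$ be defined over a number field $F'$, and suppose it is cut out by $D$ linear equations over $\Qbar$, each of height at most $h$. Then it has a basis whose heights sum to at most $D(h+\log N)+cN$, where $c$ depends only on $F'$.
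\end{lemma}

\section{A Subspace Theorem with polynomial bounds}\label{sec:subspace}

\subsection{The semistable case}
Fix $n\ge2$, $s\ge1$, and $0<\eps\le1$. Until the proof of Theorem~\ref{th:subspace}, set
\[
m=\lceil32\eps^{-2}\log4s\rceil.
\]
Call a number \emph{moderate} if it depends only on $n,s,\eps$ and lies between $1$ and $(2ns/\eps)^{C}$ for an absolute constant $C$.

\begin{theorem}\label{th:core}
There is a moderate $A$ with the following property. Let $S$ be a set of $s$ places of $F$, let $\theta_v\ge0$ satisfy $\sum_{v\in S}\theta_v\le1$, and let $\CH\ge1$. For $1\le j\le m$, consider a semistable system $(\ell_{jvi},c_{jvi})$ in $n_j\le n$ variables, of slope $\sigma_j\ge0$ and height at most $\CH$, whose weights at $v$ lie in an interval of length $\theta_v$. If
\[
t_1\ge A^{nm}\CH\quad\text{and}\quad t_{j+1}\ge A^nt_j\quad(1\le j<m),
\]
then for some $j$, the $j$th system has no solution of $h_{t_j}(x)\le-\eps t_j$.
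\end{theorem}

Toward a contradiction, suppose that each system has a solution $x_j$, and view $x=(x_1,\dots,x_m)$ as a point of $\prod_j\PP^{n_j-1}$. By a \emph{product} we mean a variety $Z=Z_1\times\dots\times Z_m$ containing $x$, with each $Z_j$ irreducible. Set
\[
\Theta(Z)=\frac{\CH}{t_1}+\sum_j\frac{\hat h(Z_j)}{t_j}.
\]
Let $d$ be a parameter, large in terms of $Z$ and all other data, and let $d_j=\lceil d/t_j\rceil$. Then $d\le d_jt_j\le2d$, and
\begin{equation}\label{eq:absorb}
\sum_jd_j\bigl(\hat h(Z_j)+\CH\bigr)\le2md\,\Theta(Z).
\end{equation}
Terms of size $O(\log d)$ are smaller than $d\,\Theta(Z)$. We write $\partial^\bi$ for the divided derivative with multi-index $\bi=(i_1,\dots,i_m)$, which has order $|i_j|$ in the $j$th set of variables.

\subsection{The auxiliary polynomial}
Set $M=\lceil nm\log_2(16/\eps)\rceil$ and $\eta=\eps/8M$, so that $1/\eta$ is moderate.

\begin{lemma}\label{lem:aux}
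There is a moderate $B_1$ such that the following holds. If $Z$ is a product with $\Theta(Z)\le1/B_1$, then for all large $d$ there is a multihomogeneous polynomial $P$, of degree at most $d_j$ in the $j$th set of variables, such that
\begin{enumerate}
\item $P$ does not vanish identically on $Z$;
\item $h(P)\le B_1d\,\Theta(Z)$;
\item $\partial^\bi P(x)=0$ whenever $|i_j|\le\eta d_j$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose the thickening. Let $R_j$ be the space of forms of degree $d_j$ in the $j$th set of variables. Let $E_j(\kappa)$ be its quotient by the forms all of whose derivatives of order at most $\kappa d_j$ vanish on $Z_j$. Counting jets at a single point of $Z_j$ gives
\[
\dim E_j(\eps/8)\ge\binom{\lfloor\eps d_j/8\rfloor+n_j-1}{n_j-1}\ge(\eps/16)^n\dim R_j.
\]
Dividing $[\eps/8,\eps/4]$ into $M$ steps of length $\eta$, we find a step $[\kappa_j,\kappa_j+\eta]$ with $\dim E_j(\kappa_j+\eta)\le2^{1/m}\dim E_j(\kappa_j)$. Set
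\[
R=\bigotimes_jR_j,\qquad E=\bigotimes_jE_j(\kappa_j+\eta),\qquad E^-=\bigotimes_jE_j(\kappa_j),\qquad D=\dim E.
\]
Then $E^-$ is a quotient of $E$ of dimension at least $D/2$, and $\dim R/D$ is bounded independently of $d$. The dual of $E$ is spanned by the functionals
\begin{equation}\label{eq:functionals}
Q\mapsto\partial^\bi Q(z),\qquad z\in Z,\quad|i_j|\le(\kappa_j+\eta)d_j,
\end{equation}
and similarly for $E^-$. By (H4), it suffices to use points with $h(z_j)\le\hat h(Z_j)+1$.

We next find elements of $E$ that have large weight at every place. For $v\in S$, the monomials in the forms $\ell_{jvi}$ are a basis of $R$. Give $\ell_{jvi}$ the weight $t_jc_{jvi}$, and add weights in products. By Theorem~\ref{th:FW}, $E_j(\kappa_j+\eta)$ is a quotient of a semistable tensor power, and so its slope is at least $d_jt_j\sigma_j$. Hence the average weights $\bar a_v$ of $E$ satisfy $\sum_v\bar a_v\ge\sum_jd_jt_j\sigma_j$. Set $a_v=\bar a_v-dm\eps\theta_v/4$, so that
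\begin{equation}\label{eq:av}
\sum_{v\in S}a_v\ge\sum_jd_jt_j\sigma_j-dm\eps/4.
\end{equation}
Let $R^v\subset R$ be spanned by the monomials of weight at least $a_v$. Each factor of $E$ has a basis of monomials adapted to the filtration at $v$. The weight of a random element of the product basis is a sum of $m$ independent variables, each confined to an interval of length $2d\theta_v$. By Hoeffding's inequality, the image of $R^v$ in $E$ has codimension at most $De^{-m\eps^2/32}\le D/4s$. These $s$ images therefore intersect in dimension at least $3D/4$, and the image of their intersection in $E^-$ has dimension at least $D/4$.

Consider the space of tuples $(P_v)_{v\in S}\in\prod_vR^v$ whose members all have the same image in $E$, using the coefficients of each $P_v$ in its monomial basis as coordinates. This space is defined over a number field that does not depend on $d$. It is cut out by at most $sD$ equations coming from~\eqref{eq:functionals}.

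To estimate heights, note that a divided derivative of order $e$ of a product of $d_j$ linear forms is a sum of at most $(n+1)^{d_j}$ terms, each obtained by replacing $e$ of the factors by one of their coefficients. By~\eqref{eq:absorb}, each equation thus has height at most a moderate multiple of $d\,\Theta(Z)$. At least $D/4$ members of the basis given by Lemma~\ref{lem:siegel} have nonzero image in $E^-$. Since heights are nonnegative, one of them has a coordinate vector $b$ with $h(b)$ at most a moderate multiple of $d\,\Theta(Z)$. Fix this tuple.

Suppose that $e_j=|i_j|\le(\kappa_j+\eta)d_j$ for all $j$, so that $e_j\le\eps d_j/4$. Since $x\in Z$, the number $\xi=\partial^\bi P_v(x)$ is the same for all $v\in S$. We claim that $\xi=0$. Let $w$ be a place of a sufficiently large field, lying over a place $v$ of $F$, and set $\alpha_{jw}=\max_i(\log|\ell_{jvi}(x_j)|_w+t_jc_{jvi})$. If $v\in S$, then expanding the derivative of $P_v$ as above gives
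\[
\log|\xi|_w\le\log|b|_w+\beta_w+\sum_j(d_j-e_j)\alpha_{jw}-a_v+\sum_je_jt_j\max_ic_{jvi}.
\]
If $v\notin S$, the same holds without the last two terms. Here $\beta_w$ accounts for the coefficients of the forms and the number of terms, and its sum over all places is at most a moderate multiple of $d\,\Theta(Z)$. The sum of the $\alpha_{jw}$ is at most $-\eps t_j$, and $\sum_v\max_ic_{jvi}\le\sigma_j+1$. If $\xi\ne0$, then the product formula and~\eqref{eq:av} give, for a moderate $B_0$,
\begin{align*}
0&\le B_0d\,\Theta(Z)+\frac{dm\eps}4-\sum_j(d_j-e_j)t_j(\eps+\sigma_j)+\sum_je_jt_j\\
&\le B_0d\,\Theta(Z)-\frac{dm\eps}4.
\end{align*}
As $m\eps>4$, this is impossible when $B_1\ge B_0$, proving the claim.

Finally, $P_v$ is nonzero in $E^-$, and so some derivative $P=\partial^\bi P_v$ with $|i_j|\le\kappa_jd_j$ does not vanish identically on $Z$. The claim gives (3), and (2) holds after enlarging $B_1$.
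\end{proof}

\subsection{Descent to a smaller product}
Set $B=2nm^2/\eta$. For an irreducible subvariety $Y$ of a projective space, define $\Pi(Y)=B^{\dim Y}\deg Y$, and for a product set $\Pi(Z)=\prod_j\Pi(Z_j)$.

\begin{lemma}\label{lem:descent}
There is a moderate $B_2$ such that the following holds when $A\ge2B$. Let $Z$ be a product with $\Theta(Z)\le1/B_1$ and $\Pi(Z_j)\le B^{n-1}$ for all $j$. Then there is a product $Z'\subsetneq Z$ with $\Pi(Z_j')\le\Pi(Z_j)$ for all $j$ and
\[
\Pi(Z')\Theta(Z')\le B_2\,\Pi(Z)\Theta(Z).
\]
\end{lemma}

\begin{proof}
Take $P$ from Lemma~\ref{lem:aux}, and set $\tau_j=\lfloor\eta d_j/nm\rfloor\ge md_j/B$. For $0\le k\le nm$, let $Y_k\subset Z$ be the common zero set of the $\partial^\bi P$ with $|i_j|\le k\tau_j$ for all $j$. Then
\[
x\in Y_{nm}\subset\dots\subset Y_0\subsetneq Z.
\]
Choosing nested components and comparing dimensions, we find $k<nm$ and an irreducible component $W\ni x$ of $Y_k$ that lies in $Y_{k+1}$. Let $c\ge1$ be its codimension in $Z$.

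Multiply the equations of $Y_k$ by all monomials that bring them to multidegree $(d_j)$. Starting from $C_0=Z$, choose successively, for $1\le i\le c$, an integer combination $P_i$ of these polynomials that vanishes on no component of $C_{i-1}$, and let $C_i$ be the part of $C_{i-1}\cdot\divi P_i$ whose components contain $W$. Such a choice exists because $W$ is a component of $Y_k$. The number of components is polynomial in $d$, and so the integers can be chosen of polynomial size. Hence for each $P_i$, the quantity $h(P_i)+\log N$ in (H2) is at most some $\beta$ which is a moderate multiple of $d\,\Theta(Z)$. We end with $C_c=eW$ for an integer $e\ge1$.

Write $z_j=\dim Z_j$ and $H^{\mathbf a}=\prod H_j^{a_j}$. We claim that
\begin{equation}\label{eq:mult}
e\ge\prod_j\tau_j^{z_j-a_j}\quad\text{whenever }\sum a_j=\dim W\text{ and }H^{\mathbf a}\cdot W>0.
\end{equation}
Take $a_j$ general hyperplanes in the $j$th factor, for each $j$. Together they meet $W$ transversally at some point $y$ lying on none of the discarded components. The local intersection number at $y$ of $Z$ with the $P_i$ and these hyperplanes is therefore $e$. We may instead intersect with the hyperplanes first~\cite[Chapters 2 and 7]{Ful}. This shows that $e$ is at least the Hilbert--Samuel multiplicity of $(P_1,\dots,P_c)$ at $y$ on a product of varieties of dimensions $z_j-a_j$. Let $\mathfrak m_j$ be the maximal ideal of $y_j$ on the $j$th of these. Since $y\in Y_{k+1}$, every $P_i$ lies in $\sum_j\mathfrak m_j^{\tau_j}$. The associated graded ring of this ideal is the tensor product of those of the $\mathfrak m_j^{\tau_j}$, and so its multiplicity is the product of theirs. This proves~\eqref{eq:mult}.

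For $J\subset\{1,\dots,m\}$, let $r(J)$ be the dimension of the projection of $W$ to the factors in $J$, and let $W_j$ be the $j$th projection. Define
\[
a_j=r([j,m])-r([j+1,m]),\qquad a_j'=r([1,j])-r([1,j-1]).
\]
Call $j$ \emph{free} if $a_j'=\dim W_j$, and let $q$ be the number of indices that are not free. For free $j$, the general fiber of the projection from the first $j$ coordinates of $W$ to the first $j-1$ is $W_j$. Cutting by general hyperplanes one factor at a time, in decreasing or increasing order, gives
\[
H^{\mathbf a}\cdot W>0\quad\text{and}\quad H^{\mathbf a'}\cdot W\ge\prod_{j\text{ free}}\deg W_j.
\]
The partial sums
\[
I_l=\sum_{j\le l}(a_j'-a_j)=r([1,l])+r([l+1,m])-\dim W
\]
are nonnegative, and submodularity of $r$ gives $I_{j-1}\ge\dim W_j-a_j'$. Thus $\sum_lI_l\ge q$. Since $d_l/d_{l+1}\ge B^n$, we obtain
\[
\prod_jd_j^{a_j'-a_j}=\prod_{l<m}(d_l/d_{l+1})^{I_l}\ge B^{nq}.
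\]
Set
\[
\Delta=m^c\prod_jd_j^{z_j-a_j'}\deg Z_j,\qquad\gamma=\prod_{j\text{ free}}\frac{\Pi(W_j)}{\Pi(Z_j)}.
\]
Combining these estimates with~\eqref{eq:mult}, and using $\Pi(Z_j)\le B^{n-1}$ for the indices that are not free,
\begin{equation}\label{eq:lower}
e\,H^{\mathbf a'}\cdot W\ge\Delta B^{nq}\,\frac{B^{\dim W}\prod_{j\text{ free}}\deg W_j}{\Pi(Z)}\ge\gamma B^q\Delta.
\end{equation}
On the other hand, with $\CL=\sum d_jH_j$, B\'ezout's theorem gives
\[
e\,H^{\mathbf a'}\cdot W\le H^{\mathbf a'}\CL^c\cdot Z\le\Delta.
\]
Hence $\gamma\le B^{-q}$.

Let $G$ be the set of free $j$ with $W_j\ne Z_j$ and $\Pi(W_j)\le\Pi(Z_j)$. This set is nonempty. Indeed, if $q\ge1$ then $\gamma<1$, while if $q=0$ then $\gamma\le1$ and $\prod W_j=W\ne Z$. Define $Z'$ by replacing $Z_j$ with $W_j$ for $j\in G$. The remaining factors of $\gamma$ are at least one, and so $\Pi(Z')\le\gamma\,\Pi(Z)$.

It remains to bound $\hat h(W_j)$ for $j\in G$. Apply (H3) to $W$, and then (H1) and (H2) at each of the $c$ intersections. Since $\bar\CL-d_j\bar H_j$ is a nonnegative combination of the $\bar H_i$, we get
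\begin{align*}
d_j\hat h(W_j)\,e\,H^{\mathbf a'}\cdot W&=d_j\bar H_j\bar H^{\mathbf a'}\cdot C_c\\
&\le\bar H^{\mathbf a'}\bar\CL^{c+1}\cdot Z+c\beta\,H^{\mathbf a'}\CL^c\cdot Z\\
&\le\Delta\Bigl(m\sum_id_i\hat h(Z_i)+c\beta\Bigr),
\end{align*}
where the last line uses (H3) for $Z$. By~\eqref{eq:lower}, $\gamma\,\hat h(W_j)/t_j$ is at most a moderate multiple of $\Theta(Z)$. Summing over $j\in G$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:core}]
Take $A=2BB_1B_2$, and start with $Z=\prod\PP^{n_j-1}$, for which $\Pi(Z)\le B^{nm}$ and $\Theta(Z)=\CH/t_1$. Since $\Pi\ge1$, any product reached in at most $nm$ applications of Lemma~\ref{lem:descent} satisfies
\[
\Theta\le(BB_2)^{nm}\CH/t_1\le1/B_1.
\]
The lemma can thus be applied $nm$ times. Each application lowers the dimension, which was less than $nm$ at the start, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:subspace}]
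Let $V'$ be the destabilizing subspace and $T$ its common zero set. Then $V'$ is semistable of nonnegative slope. Row reduction gives a basis of $V'$, which we use as coordinates, and a basis adapted to each filtration. This defines a system of height at most $(2ns)^{O(1)}\CH$. Each $x\notin T$ gives a nonzero point for it, of twisted height at most $h_t(x)+(2ns)^{O(1)}\CH$. If (1) failed for large $C$, we could choose $m$ parameters greedily so as to contradict Theorem~\ref{th:core} with $\eps/2$ in place of $\eps$.

For (2), the parameters of the solutions outside $T$ lie in the intervals from (1) or in $[\CH,\omega^m\CH]$. They are covered by $O(m\eps^{-1}\log\omega)$ intervals $[t,(1+\eps/2)t]$ with $t\ge(2ns/\eps)^C\CH$. The twisted height is $1$-Lipschitz in its parameter, so all solutions from one such interval satisfy $h_t(x)\le-\eps t/2$. If $n$ of them were linearly independent, the product formula for their determinant would give $\sum h_t(x)\ge-(2ns)^{O(1)}\CH$. This is impossible for large $C$.
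\end{proof}

\section{Orbits near zero}\label{sec:holes}

\subsection{The solenoid}
Fix multiplicatively independent $p_1,\dots,p_5\in\Sigma$, generating a semigroup $\Sigma_0$. From now on, implied constants depend only on these numbers. Let $g=p_1\cdots p_5$, let $S$ consist of $\infty$ and the primes dividing $g$, and let $s=|S|$. Set
\[
\Lambda=\Z[1/g],\qquad X=\Bigl(\prod_{v\in S}\Q_v\Bigr)\Big/\Lambda,\qquad\|x\|=\min_{\rho\in\Lambda}\max_{v\in S}|x_v-\rho|_v.
\]
An element $u\in\Z^5$ acts on $X$ as multiplication by $p^u=\prod p_k^{u_k}$. Taking the quotient by $\prod_{v\ne\infty}\Z_v$ gives a factor map $\pi\colon X\to\T$, which identifies $X$ with the inverse limit of $(\T,T_g)$. Likewise $\CK(X)$ is the inverse limit of $(\CK(\T),T_g)$. Thus $\Sigma_0$-invariant measures on $\T$ and $\CK(\T)$ lift to $\Z^5$-invariant measures on $X$ and $\CK(X)$. Since $g$ contracts $\pi^{-1}(0)$ to $0$, an invariant measure on $X$ and its projection have the same mass at zero.

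\subsection{Holes}
Define linear functionals on $\R^5$ by $\chi_v(u)=\sum_ku_k\log|p_k|_v$, so that $\sum_{v\in S}\chi_v=0$. Let $\kappa\ge1$ be a common Lipschitz constant for them in the maximum norm. Given a nonzero $x\in X$, fix a representative, and for $\rho\in\Lambda$ set
\[
f_\rho(u)=\min_{v\in S}\bigl(-1-\log|x_v-\rho|_v-\chi_v(u)\bigr).
\]
A nonempty set $\{f_\rho>0\}$ is a \emph{hole} of $x$, and its \emph{depth} is $\sup f_\rho\in(0,\infty]$. (For $\times2,\times3$, compare the triangles pictured in~\cite{DH}.) Holes are convex. They are disjoint, because $\prod_{v\in S}|\rho-\rho'|_v\ge1$ for distinct $\rho,\rho'\in\Lambda$. The function $\phi_x=\max(0,\sup_\rho f_\rho)$ is $\kappa$-Lipschitz, and
\[
\phi_x(u)=\max(0,-1-\log\|p^ux\|)\quad\text{for }u\in\Z^5.
\]

\begin{lemma}\label{lem:shape}
Let $f=\min_v(a_v-\chi_v)$, where the $a_v\in\R\cup\{\infty\}$ are not all infinite, and suppose $U=\{f>0\}$ is nonempty.
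\begin{enumerate}
\item\label{it:span} If some of the $\chi_v$ satisfy a linear relation with positive coefficients, then they span the dual of $\R^5$.
\item\label{it:diam} If $\sup f=M<\infty$, then $U$ has diameter $O(M)$.
\item\label{it:climb} If $\sup f\ge M>0$, then every point of $U$ is within $O(M)$ of a point where $f\ge M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For finite $v$, the coefficient vector of $\chi_v$ is a negative multiple of a nonzero vector of nonnegative integers. A positive relation must therefore involve $\chi_\infty$, and it places $(\log p_k)_k$ in the rational subspace spanned by the other functionals involved. By multiplicative independence, this subspace is not proper. This proves (1).

If $\sup f=M<\infty$, then linear programming duality gives a probability vector $(\alpha_v)$, from a fixed finite set, such that $\sum\alpha_v(a_v-\chi_v)$ is identically $M$. On $U$, each $\chi_v$ with $\alpha_v>0$ is then confined to an interval of length $M/\alpha_v$, and (2) follows from (1).

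When $\sup f$ is finite, (3) follows from (2) and concavity by moving toward a maximum. Otherwise, the $\chi_v$ with $a_v<\infty$ satisfy no positive relation. They are then all at most $-1$ on some vector, which can be chosen from a fixed finite set, and we move along this vector.
\end{proof}

Set $C_0=\lceil2s\kappa\rceil+1$. For an integer $k\ge2$, say that $j\ge0$ is \emph{$k$-crowded} if for some $x$, there are $C_0k$ distinct holes in which $\phi_x$ reaches $2^j$ within a single cube of side $k2^j$. The point $x$ may depend on $j$.

\begin{proposition}\label{prop:crowded}
The number of $k$-crowded integers is $O(k^3\log k)$.
\end{proposition}

\begin{proof}
Set $n=C_0k$ and $\eps=1/(s\kappa k)$. Let $j$ be $k$-crowded, and set $t=2^j/\eps$. There are distinct $\rho_1,\dots,\rho_n\in\Lambda$ and points $u_i$ in one cube of side $k2^j$ with $f_{\rho_i}(u_i)\ge2^j$. Write $w_{vi}=\chi_v(u_i)$. Then $\sum_vw_{vi}=0$, and for fixed $v$ the $w_{vi}$ lie in an interval of length $t/s$.

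For $J\subset\{1,\dots,n\}$, let $V(J)$ be the space of forms $\sum_{i\in J}b_iY_i$ with $\sum b_i=0$. For each $v$, choose $i(v)\in J$ maximizing $w_{vi}$, and give the basis element $Y_i-Y_{i(v)}$ the weight $w_{vi}$. The weight of a form is then the least $w_{vi}$ with $b_i\ne0$. For $V=V(\{1,\dots,n\})$, we have
\[
\slope(V)=-\frac1{n-1}\sum_v\max_iw_{vi}\ge-\frac t{n-1}\ge-2^{j-1}.
\]

We claim that some $V(J)$ is semistable of slope at least $-2^{j-1}$. Let $V'\subset V$ be the destabilizing subspace, and let $T\subset\Qbar^n$ be its zero set, which contains $(1,\dots,1)$. If $y\in T$ has no zero coordinate, then $(b_i)\mapsto(b_iy_i)$ maps $V'$ injectively into $V$ and preserves all weights. Its image has maximal slope, and so equals $V'$. Thus $T$ is stable under coordinatewise multiplication by $y$. Such $y$ span $T$, and so $T$ is a unital subalgebra of $\Qbar^n$. It therefore consists of the vectors that are constant on the blocks of some partition. Then $V'$ is the direct sum of the spaces $V(J)$ over these blocks, compatibly with the filtrations. Every nonzero summand has maximal slope, proving the claim.

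Fix $i_0\in J$, and use the $Y_i-Y_{i_0}$ as coordinates for $V(J)$. The resulting system has coefficients in $\{0,\pm1\}$. The point $(\rho_i-\rho_{i_0})_{i\in J\setminus\{i_0\}}$ is nonzero and integral outside $S$, and for $v\in S$,
\[
\log|\rho_i-\rho_{i(v)}|_v\le-2^j-w_{vi}.
\]
Add $2^{j-1}$ to the weights at $\infty$, and then divide all weights by $t$. We obtain a semistable system of nonnegative slope, with $\theta_v=1/s$, having a solution of $h_t\le-2^j=-\eps t$.

In Theorem~\ref{th:core}, we now have $m=O(k^2)$ and $\log A=O(\log k)$. So apart from the first $O(nm\log A)$ integers, the $k$-crowded integers lie in fewer than $m$ intervals of length $O(n\log A)$.
\end{proof}

\begin{proposition}\label{prop:sparse}
For every $\eps>0$ there are $L,\theta>0$ such that for all nonzero $x\in X$ and all $R\ge1$,
\[
\bigl|\{u\in\Z^5\cap[-R,R]^5:L\le\phi_x(u)\le\theta R\}\bigr|\le\eps R^5.
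\]
\end{proposition}

\begin{proof}
Let $k_j$ be the largest power of two $k\le2^j$ such that $j$ is not $k'$-crowded for any power of two $2\le k'\le k$. By Proposition~\ref{prop:crowded}, $k_j=k$ for only $O(k^3\log2k)$ values of $j$. Hence
\begin{equation}\label{eq:sum}
\sum_jk_j^{-4}<\infty.
\end{equation}

Let $0<\delta<1$. Suppose $2^j\le\delta R$, and let $k$ be the largest power of two not exceeding $\min(k_j,R/2^j)$. By Lemma~\ref{lem:shape}, the holes of depth in $[2^j,2^{j+1})$ that meet $[-R,R]^5$ lie in a cube of side $O(R)$, and each contains $O(2^{5j})$ lattice points. Cover this cube by $O((R/k2^j)^5)$ cubes of side $k2^j$. In each of these, only $O(k)$ holes reach $2^j$; for $k=1$ this follows from disjointness and the Lipschitz bound. These holes thus contain $O(R^5k^{-4})$ lattice points. Summing over $j$, the holes of depth in $[L,\delta R]$ contribute
\[
O\Bigl(R^5\Bigl(\delta^4+\sum_{2^j\ge L/2}k_j^{-4}\Bigr)\Bigr).
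\]

By Lemma~\ref{lem:shape}, each deeper hole meeting $[-R,R]^5$ contains a ball of radius $\delta R/\kappa$ within distance $O(R)$ of the origin. There are therefore $O(\delta^{-5})$ such holes. In each one, the points with $\phi_x\le\theta R$ lie in $s$ slabs of width $O(\theta R)$. We may assume $\theta R\ge L\ge1$, and so these holes contribute $O(\theta\delta^{-5}R^5)$. Choose $\delta$, then $\theta$, and choose $L$ using~\eqref{eq:sum}.
\end{proof}

\begin{corollary}\label{cor:uniform}
For every $\eps>0$ there is $\delta>0$ such that every $\Sigma_0$-invariant probability measure on $\T$ gives mass at most $\eps$ to $(-\delta,\delta)\setminus\{0\}$.
\end{corollary}

\begin{proof}
Lift the measure to $X$, integrate the inequality in Proposition~\ref{prop:sparse}, and let $R\to\infty$. By invariance, $\{0<\|x\|\le e^{-L-1}\}$ has mass at most $\eps$. If $\pi(x)\in(-\delta,\delta)\setminus\{0\}$, then $0<\|g^kx\|\le\max(g^k\delta,2^{-k})$. Choose $k$ large and then $\delta$ small.
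\end{proof}

\subsection{Avoiding the largest holes}
Proposition~\ref{prop:sparse} does not control holes whose size is comparable to $R$. We show that these cannot fill the cube, unless one of them contains its center.

\begin{proposition}\label{prop:subcube}
For every $\eps>0$ there are $N,L\in\N$ such that the following holds for all sufficiently large multiples $R$ of $N$. If $\phi_x(0)\le\sqrt R$, then in one of the cubes of side $R/N$ tiling $[-R,R)^5$, the proportion of lattice points with $\phi_x>L$ is at most $\eps$.
\end{proposition}

\begin{proof}
Otherwise, for each $k$ there is a counterexample $x_k$ with $N=L=k$ and $R_k\ge k^2$. Along a subsequence, $\phi_{x_k}(R_ku)/R_k$ converges locally uniformly to a function $\psi\ge0$ with $\psi(0)=0$. Write $Q=(-1,1)^5$.

The set $Q\cap\{\psi=0\}$ is null. Indeed, if it had measure $\gamma>0$, then the small cubes meeting its dilate by $R_k$ would contain at least $\eps\gamma R_k^5$ lattice points with $k<\phi_{x_k}\le o(R_k)$. This contradicts Proposition~\ref{prop:sparse}.

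For large $k$, a compact connected subset of $\{\psi>0\}$ lies in a single rescaled hole. Passing to limits of the constants defining these holes, each component of $\{\psi>0\}$ has the form $\{f>0\}$, where $f$ is as in Lemma~\ref{lem:shape} and equals $\psi$ on the component. For fixed $l$, only finitely many integers are $l$-crowded. By Lemma~\ref{lem:shape}\eqref{it:climb}, it follows that only $O(l)$ components of depth at least $1/l$ meet $Q$. By Lemma~\ref{lem:shape}\eqref{it:diam}, the components $U$ therefore satisfy
\begin{equation}\label{eq:diam}
\sum_U\operatorname{diam}(U\cap Q)^4<\infty.
\end{equation}

Some component $U$ meets $Q$. As $\psi(0)=0$, a facet of $U$ also meets $Q$. Choose a direction $e$ pointing out of this facet, with $\chi_v(e)\ne0$ for all $v$. By~\eqref{eq:diam} and the Borel--Cantelli lemma, almost every line in direction $e$ meets only finitely many components within $Q$. Almost every such line also meets $Q\cap\{\psi=0\}$ in a null set, and avoids the countably many intersections of two nonparallel hyperplanes bounding components.

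Take such a line through the facet. At the point where it leaves $U$, it must enter another component. It leaves through a level set of some $\chi_v$ with $\chi_v(e)>0$, and enters through a level set of some $\chi_w$ with $\chi_w(e)<0$. These hyperplanes must be parallel, and so $\chi_w$ is a negative multiple of $\chi_v$. This contradicts Lemma~\ref{lem:shape}\eqref{it:span}.
\end{proof}

\section{Invariant random compacts on the circle}\label{sec:ircs}

\subsection{Measures carried by an IRC}
As in~\cite{KS,Sch}, we study an IRC by placing additional structure on the random set. Let $\CZ$ be the compact space of pairs $(K,\nu)$, where $K\in\CK(\T)$ and $\nu$ is a probability measure with $\nu(K)=1$. Given a probability measure $\lambda$ on $\CZ$, sample $(K,\nu)$ from $\lambda$ and then two independent points $x,x'$ from $\nu$. Let $\sigma_\lambda$ be the law of $x-x'$.

The map $\lambda\mapsto\sigma_\lambda$ is continuous and equivariant. We have $\sigma_\lambda(\{0\})=0$ if and only if $\nu$ is almost surely nonatomic, and in that case $\sigma_\lambda$ is nonatomic. Let $\CC$ be the convex set of $\Sigma_0$-invariant $\lambda$ with this property.

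\begin{lemma}\label{lem:closed}
If the $\lambda_k$ are $\Sigma_0$-invariant and $\sigma_{\lambda_k}(\{0\})\to0$, then every weak* limit point $\lambda$ of the sequence lies in $\CC$. In particular, $\CC$ is compact.
\end{lemma}

\begin{proof}
With $\eps$ and $\delta$ as in Corollary~\ref{cor:uniform}, we have $\sigma_{\lambda_k}((-\delta,\delta))\le\eps+o(1)$. Since the arc is open, $\sigma_\lambda(\{0\})\le\eps$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $\tilde\mu$ be an ergodic nonfinitary IRC for the action of $\Z^5$ on $X$. Then its projection to $\CK(\T)$ is the first marginal of an element of $\CC$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and an integer $M\ge1/\eps$, and take $N$ and $L$ from Proposition~\ref{prop:subcube}. As $R\to\infty$, the small cubes in that proposition form $(2N)^5$ F\o lner sequences. By the Mean Ergodic Theorem, there are an infinite set $K\in\CK(X)$ and a sequence $R\to\infty$ along which the orbit of $K$ equidistributes for $\tilde\mu$ in each of them.

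Fix a finite subset of $K$ so large that every coloring of its pairs with $(2N)^5$ colors has a monochromatic set of size $M$; this is possible by Ramsey's theorem. For large $R$, Proposition~\ref{prop:subcube} applies to the difference of any two of its points. Color each pair by a cube given by the proposition. Passing to a subsequence, we obtain $M$ points of $K$ and one of the F\o lner sequences, say $(Q_R)$, such that each pair $x\ne x'$ of these points satisfies
\[
\|p^u(x-x')\|\ge e^{-L-1}
\]
for all but a proportion $\eps$ of the $u\in Q_R$.

Let $\nu_0$ be the uniform measure on the $M$ points, and take a weak* limit of the averages of $\delta_{(p^uK,\,p^u\nu_0)}$ over $u\in Q_R$. The limit is invariant and has first marginal $\tilde\mu$. Its law of differences gives mass at most $1/M+\eps\le2\eps$ to the open set $\{\|x\|<e^{-L-1}\}$, and hence to $0$. Projecting to $\T$ preserves the mass at zero. We obtain a $\Sigma_0$-invariant $\lambda$ on $\CZ$ with the required marginal and $\sigma_\lambda(\{0\})\le2\eps$. Now let $\eps\to0$ and apply Lemma~\ref{lem:closed}.
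\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mu$ be a nonfinitary IRC, and lift it to $\CK(X)$. Almost every ergodic component of the lift is nonfinitary. The first marginals of elements of $\CC$ form a compact convex set. By Lemma~\ref{lem:lift}, this set contains the projections of these components, and so it contains $\mu$. Thus the elements of $\CC$ with marginal $\mu$ form a nonempty compact convex set. It is preserved by $\Sigma$, since the maps $T_n$ commute and are finite-to-one. The Markov--Kakutani Theorem gives a fixed point, proving~\eqref{it:carry}.

For~\eqref{it:card}, fix $k$ and let $\mu_l\to\mu$ be IRCs. The maps $T_n$ do not increase cardinality, and so under an IRC they preserve it almost surely. Hence $\mu_l=\mu_l'+\mu_l''$, where the summands are invariant and are concentrated on $\{|K|\le k\}$ and $\{|K|>k\}$ respectively. The first of these sets is closed. It therefore suffices to show that every limit point of $\mu_l''$ is concentrated on $\{|K|>k\}$.

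Under $\mu_l''$, we can choose $k+1$ distinct points of $K$ with invariant joint law. When $K$ is finite we choose them uniformly, and when $K$ is infinite we sample from the measure given by~\eqref{it:carry}. By Corollary~\ref{cor:uniform}, the event that two of them are within $\delta$ has mass at most $(k+1)^2\eps$, uniformly in $l$. In any limit of the joint laws, the points thus remain distinct and lie in $K$. This proves~\eqref{it:card}.

For $\lambda\in\CC$, the measure $\int\nu\,d\lambda$ is nonatomic and $\Sigma_0$-invariant, and so it has full support by Furstenberg's theorem~\cite{Fur}. The function $\lambda\mapsto\int\nu(I)\,d\lambda$ is therefore positive and lower semicontinuous on the compact set $\CC$. Its minimum $c(I)$ satisfies~\eqref{it:arc}.
\end{proof}

\subsection{Measure rigidity implies IC-rigidity}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Let $\mu$ be a nonfinitary IRC, and let $\lambda$ be the law given by Theorem~\ref{th:main}\eqref{it:carry}. Then $\sigma_\lambda$ is nonatomic and $\Sigma$-invariant, and so it is Lebesgue measure. For every integer $a\ne0$,
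\[
\int|\hat\nu(a)|^2\,d\lambda=\hat\sigma_\lambda(a)=0.
\]
Hence $\nu$ is almost surely Lebesgue measure, and $\mu=\delta_\T$.

An ergodic IRC other than $\delta_\T$ is thus concentrated on sets of some finite size $k$. Since $\Sigma$ is amenable, it is the image of an ergodic measure $\zeta$ on $\T^k$. For $a\in\Z^k$, the law of $a\cdot x$ under $\zeta$ is ergodic. It is either Lebesgue measure or has atoms. In the second case, its atoms of maximal mass form a finite invariant set, which has full measure and consists of rationals. The $a$ of the second kind form a subgroup of $\Z^k$ with torsion-free quotient, and $\hat\zeta$ vanishes outside this subgroup. Its annihilator is a subtorus, which leaves $\zeta$ invariant. Considering a basis of the subgroup shows that $\zeta$ is supported on finitely many rational cosets of this subtorus.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
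A semigroup without five independent elements involves only finitely many primes, and so has only $(\log N)^{O(1)}$ elements up to $N$. Thus $\Sigma$ has five independent elements. Under the stated growth condition, Einsiedler and Fish~\cite{EiF} show that every ergodic $\Sigma$-invariant measure is Lebesgue measure or has finite support. Finite invariant sets consist of rationals, so the ergodic decomposition shows that Lebesgue measure is the only nonatomic invariant measure. Theorem~\ref{th:rigid} now applies.
\end{proof}

\end{document}
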